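\documentclass{amsart}
\usepackage{amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{xrem}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\AlgLat}{AlgLat}

\begin{document}

\title[$C^*$-algebras acting on Banach spaces]{$C^*$-algebras acting on Banach spaces: Comparison, reflexivity, and transitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the density theorems of von Neumann and Kaplansky, and Kadison's transitivity theorem, to bounded representations of arbitrary $C^*$-algebras on arbitrary Banach spaces. A bounded operator which preserves the closed invariant subspaces of a nondegenerate representation is shown to be a strong limit of a bounded net from the algebra. It follows that every topologically irreducible representation is similar to a $*$-representation on a Hilbert space, which settles a problem going back to Barnes. The method is to compare vectors by means of support projections and contractive factorizations in the second dual.
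\end{abstract}

\maketitle

\section{Introduction and notation}

Blecher and Neal \cite{BN}, building on work of Ortega, R{\o}rdam, and Thiel \cite{ORT}, study principal one-sided ideals of an operator algebra by passing to the second dual. There an inclusion of ideals becomes an inequality between support projections, and a contractive module map becomes a factorization through a contraction. One then has to bring the conclusion back down to the algebra (see \cite[Theorem 2.2 and Section 5]{BN}). Similar steps appear below, where we study the cyclic submodules of a Banach module over a $C^*$-algebra, in order to settle two problems about representations on Banach spaces.

Let $\pi$ be a bounded nondegenerate homomorphism from a $C^*$-algebra $A$ into the bounded operators $B(X)$ on a complex Banach space $X$. Write $\AlgLat \pi(A)$ for the algebra of those $T \in B(X)$ which leave invariant every closed $\pi(A)$-invariant subspace. The problems are these.
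\begin{enumerate}
\item[(A)] If $\pi(A)$ has no nontrivial closed invariant subspace, must $X$ be a Hilbert space in an equivalent norm, with $\pi$ similar to a $*$-representation?
\item[(B)] Is the strong operator closure of $\pi(A)$ always {\em reflexive}, that is, equal to $\AlgLat \pi(A)$?
\end{enumerate}
For a $*$-representation, (B) is von Neumann's density theorem. Its proof rests on the fact that invariant subspaces are ranges of projections in the commutant. On a Banach space there may be no such projections, as one sees already for $C[0,1]$ acting on itself.

Problem (A) was studied by Barnes \cite{Bar} in 1974. He obtained a positive answer under additional hypotheses, for instance when $X$ is a reflexive space and some subset of $\pi(A)$ has a nonzero finite dimensional common kernel. For commutative $A$, problem (B) has a positive answer. This began with Bade's theorem on complete Boolean algebras of projections \cite{Bade}, and the general commutative case may be found in \cite{HO1,AAK}. Hadwin and Orhon carried part of Bade's theory over to noncommutative $C^*$-algebras in \cite{HO2}. The case of (B) in which $A$ acts on itself is Shul'man's theorem on operators preserving left ideals \cite{Shu}. If $X$ is assumed to be a Hilbert space, both problems are settled by Haagerup's similarity theorem \cite{Haa}, which applies to representations with a finite cyclic set (see \cite[Chapter 7]{Pis}). A solution of the full similarity problem has recently been announced \cite{OAI}. That work again concerns Hilbert spaces, and we do not use it. As far as we know, both (A) and (B) have remained open for general $A$ and $X$.

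We answer both in the affirmative, with no restriction on $A$ or $X$. In Section 2 we define a subequivalence relation on the predual of a von Neumann algebra, resembling the factorizations in \cite{BN}, and prove a comparison theorem for it. This yields a Lusin type theorem, which is our means of descending from $A^{**}$ to $A$. In Section 3 we solve (B). The main point is that an operator which decreases support projections must satisfy a norm inequality. It then induces a module map, and so is implemented by an element of $A^{**}$. The norm control gives a Kaplansky density theorem, from which we deduce (A) in Section 4. In an appendix we show that a natural weakening of the hypothesis in (A) does not suffice. This answers a question of Akemann and Bice \cite{AB}.

Standing convention: $A$ is a $C^*$-algebra, $M = A^{**}$, and $X \neq 0$ is a complex Banach space. Also $\pi : A \to B(X)$ is a bounded homomorphism which is {\em nondegenerate}, in the sense that $\pi(A)X$ has dense span. We write $ax$ for $\pi(a)x$, and a {\em submodule} is a $\pi(A)$-invariant subspace. If $(u_\lambda)$ is an approximate identity for $A$ then $u_\lambda x \to x$ for all $x \in X$. In particular $x \in \overline{Ax}$. Projections are selfadjoint, and $p^\perp = 1 - p$.

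If $N$ is a von Neumann algebra then its predual $N_*$ is an $N$-bimodule, via
$$\langle m \omega t, y \rangle = \langle \omega, t y m \rangle, \qquad \omega \in N_*, \; m,t,y \in N .$$
In Sections 1--3 the value of $\omega \in N_*$ is always written with angle brackets, so that an expression like $\omega(p-q)$ is a module product. The {\em right support} $s(\omega)$ is the smallest projection $p \in N$ with $\omega p = \omega$.

\begin{lemma} \label{dens} Let $B$ be a weak* dense $C^*$-subalgebra of a von Neumann algebra $N$.
\begin{enumerate}
\item If $\omega \in N_*$ and $m \in N$, then $m\omega$ is in the norm closure of $\{ b \omega : b \in B, \Vert b \Vert \leq \Vert m \Vert \}$.
\item If $F$ is a closed subspace of $N_*$ with $BF \subset F$, then $F = N_* s$ for a projection $s \in N$. If also $FB \subset F$ then $s$ is central.
\end{enumerate}
\end{lemma}

\begin{proof} The map $m \mapsto m\omega$ is continuous from the weak* topology to the weak topology. So (1) follows from the Kaplansky density theorem and convexity. By (1) and its right-hand version, invariance of $F$ under $B$ implies invariance under $N$ on the same side. Now (2) is the standard description of invariant subspaces of a predual \cite[Theorem III.2.7]{Tak}.
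\end{proof}

For $x \in X$ and $\phi \in X^*$ we define the {\em coefficient} $[x,\phi] \in A^* = M_*$ by
$$\langle [x,\phi], a \rangle = \phi(ax), \qquad a \in A .$$
This is bilinear in $x$ and $\phi$, and has norm at most $\Vert \pi \Vert \Vert x \Vert \Vert \phi \Vert$. By nondegeneracy, $\langle [x,\phi], 1 \rangle = \phi(x)$. Although $M$ need not act on $X$, it does act on $X^*$. Namely, for $t \in M$ define $\phi t \in X^*$ by $(\phi t)(x) = \langle [x,\phi], t \rangle$.

\begin{lemma} \label{coef} For $a \in A$, $t \in M$, $x \in X$ and $\phi \in X^*$, we have $[ax,\phi] = a [x,\phi]$ and $[x,\phi t] = [x,\phi] t$.
\end{lemma}

\begin{proof} At $b \in A$, both sides of the first identity take the value $\phi(bax)$. Using this identity,
$$\langle [x,\phi t], b \rangle = (\phi t)(bx) = \langle b[x,\phi], t \rangle = \langle [x,\phi], tb \rangle = \langle [x,\phi] t, b \rangle . \qedhere$$
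\end{proof}

The next result is the analogue for Banach modules of the fact that principal one-sided ideals are ordered by their support projections.

\begin{proposition} \label{supp} If $x,y \in X$, then $y \in \overline{Ax}$ iff $s([y,\phi]) \leq s([x,\phi])$ for all $\phi \in X^*$.
\end{proposition}

\begin{proof} Let $p = s([x,\phi])$. Then $[ax,\phi] p^\perp = a [x,\phi] p^\perp = 0$ for all $a \in A$. Hence $[y,\phi] p^\perp = 0$ if $y \in \overline{Ax}$. Conversely, suppose that the inequalities hold and that $\phi$ annihilates $Ax$. Then $[x,\phi] = 0$, so $[y,\phi] = 0$, so $\phi(y) = 0$. The Hahn--Banach theorem gives $y \in \overline{Ax}$.
\end{proof}

\section{Comparison of normal functionals}

In this section $N$ is any von Neumann algebra.

\begin{definition} For $\rho, \omega \in N_*$ we write $\rho \precsim \omega$ if $\rho = c \, \omega$ for some contraction $c \in N$.
\end{definition}

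Clearly $\rho \precsim \omega$ implies $\Vert \rho \Vert \leq \Vert \omega \Vert$. Two functionals need not be comparable. However, they become so after they are split on the right by a suitable projection.

We will need the following facts about Haagerup's space $L^1(N)$ (see \cite[Chapters I and II]{Terp} or \cite{Hiai}). There is a von Neumann algebra $R \supset N$ with a faithful normal semifinite trace $\tau$, and a one-parameter group $(\theta_u)_{u \in \mathbb{R}}$ of automorphisms of $R$ whose fixed point algebra is $N$. The $\tau$-measurable operators affiliated with $R$ form a $*$-algebra $\tilde{R}$. Each $\theta_u$ extends to a $*$-automorphism of $\tilde{R}$ which respects the functional calculus. Finally, there is a linear bijection $\omega \mapsto h_\omega$ from $N_*$ onto
$$\{ h \in \tilde{R} : \theta_u(h) = e^{-u} h \text{ for all } u \in \mathbb{R} \},$$
and $h_{m \omega t} = m h_\omega t$ for $m,t \in N$.

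\begin{lemma} \label{doug} If $\rho, \omega \in N_*$ and $h_\rho^* h_\rho \leq h_\omega^* h_\omega$, then $\rho \precsim \omega$.
\end{lemma}

\begin{proof} This is the usual factorization argument. Put $h = h_\omega$ and $k = h_\rho$, and let $\ell$ be the range projection of $h$. The intersection $\mathcal{D}$ of the domains of $h^*h$ and $k^*k$ is $\tau$-dense, and hence is a core for $h$ and $k$. For $\zeta \in \mathcal{D}$ we have $\Vert k \zeta \Vert \leq \Vert h \zeta \Vert$. So there is a unique contraction $c$ with $c = c\ell$ and $c h \zeta = k \zeta$ for $\zeta \in \mathcal{D}$. By uniqueness $c$ commutes with the unitaries in $R'$. Thus $c \in R$, and $ch = k$ in $\tilde{R}$.

Applying $\theta_u$ and cancelling $e^{-u}$, we get $\theta_u(c) h = k$. Also $\theta_u(\ell) = \ell$, so that $\theta_u(c) = \theta_u(c) \ell$. By uniqueness again, $\theta_u(c) = c$. Hence $c \in N$ and $\rho = c \, \omega$.
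\end{proof}

\begin{theorem} \label{comp} Let $\rho, \omega \in N_*$, and let $p \in N$ be a projection. There is a projection $r \in N$ with $r \leq p$ such that
$$\rho r \precsim \omega r \qquad \text{and} \qquad \omega(p-r) \precsim \rho(p-r) .$$
\end{theorem}

\begin{proof} Let $g = p (h_\omega^* h_\omega - h_\rho^* h_\rho) p$, a selfadjoint element of $\tilde{R}$. Let $r \leq p$ be its spectral projection for $(0,\infty)$. Since $\theta_u(g) = e^{-2u} g$, we have $\theta_u(r) = r$ for all $u$. So $r \in N$. Now $r g r \geq 0$ says that $h_{\rho r}^* h_{\rho r} \leq h_{\omega r}^* h_{\omega r}$. Similarly, $(p-r) g (p-r) \leq 0$ is the reverse inequality for $\rho(p-r)$ and $\omega(p-r)$. Apply Lemma \ref{doug} to each.
\end{proof}

We use this to replace a factorization over $N$ by an exact factorization over a dense subalgebra.

\begin{theorem} \label{lus} Let $B$ be a weak* dense $C^*$-subalgebra of $N$. Given $\omega \in N_*$, $m \in N$ and $\epsilon > 0$, there exist $b \in B$ and a projection $r \in N$ with
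$$b \, \omega r = m \omega r, \qquad \Vert b \Vert \leq \Vert m \Vert + \epsilon, \qquad \Vert \omega r^\perp \Vert \leq \epsilon .$$
\end{theorem}

\begin{proof} Let $\delta_k = 2^{-k-1} \epsilon$ for $k \geq 0$. Set $m_0 = m$ and $r_0 = 1$, and suppose that $m_k \in N$ and a projection $r_k \in N$ have been chosen. By Lemma \ref{dens} (1) there is $b_k \in B$ with $\Vert b_k \Vert \leq \Vert m_k \Vert$ such that $\rho_k = (m_k - b_k) \omega$ has norm at most $\delta_k^2$. Apply Theorem \ref{comp} to $\rho_k$, $\delta_k \omega$ and $r_k$. We obtain a projection $r_{k+1} \leq r_k$ with
$$\rho_k r_{k+1} \precsim \delta_k \omega r_{k+1}, \qquad \delta_k \omega (r_k - r_{k+1}) \precsim \rho_k (r_k - r_{k+1}) .$$
By the first relation there is $m_{k+1} \in N$ with $\Vert m_{k+1} \Vert \leq \delta_k$ and
\begin{equation} \label{tel} (m_k - b_k) \omega r_{k+1} = m_{k+1} \omega r_{k+1} . \end{equation}
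By the second, $\Vert \omega (r_k - r_{k+1}) \Vert \leq \Vert \rho_k \Vert / \delta_k \leq \delta_k$.

Let $b = \sum_k b_k$ and $r = \inf_k r_k$. The series converges in norm, so $b \in B$, and $\Vert b \Vert \leq \Vert m \Vert + \sum_k \delta_k = \Vert m \Vert + \epsilon$. Multiplying \eqref{tel} on the right by $r$ and summing gives
$$(m - b_0 - \cdots - b_k) \omega r = m_{k+1} \omega r \to 0 .$$
Thus $m \omega r = b \, \omega r$. Finally, $\omega r_k^\perp \to \omega r^\perp$ weakly, and $\Vert \omega r_k^\perp \Vert \leq \sum_{j<k} \delta_j \leq \epsilon$.
\end{proof}

\begin{xrem} The iteration above is patterned on the proofs of Kadison's transitivity theorem \cite{Kad}, and of the noncommutative Lusin theorem of Tomita and Sait\^o (see \cite{Sai} or \cite[Theorem II.4.15]{Tak}). The latter theorem gives $bp = mp$ for a large projection $p$, and hence $b p \omega = m p \omega$. This cuts $\omega$ on the wrong side for us. Indeed $p[x,\phi]$ is in no evident way a coefficient of $x$, whereas $[x,\phi] r = [x,\phi r]$ is one. Theorem \ref{comp} is what allows the cut to be made on the right, without any finiteness assumption on $N$.
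\end{xrem}

\section{Reflexivity and Kaplansky density}

We will have to treat finitely many functionals at once. Fix $n$, and let $N = M_n(M)$. This contains $M_n(A)$ as a weak* dense $C^*$-subalgebra. We identify $N_*$ with $M_n(M_*)$ by the pairing $\sum_{i,j} \langle \omega_{ij}, y_{ji} \rangle$. The module actions of $N$ on $N_*$ are then given by matrix multiplication. Let $e$ be the matrix unit $e_{11} \in N$, and identify $M$ with $eNe$ and $A$ with $e M_n(A) e$. Then $e N_*$ is the space of rows of length $n$ over $M_*$.

For a row $\Phi = (\phi_1, \ldots, \phi_n)$ of elements of $X^*$, set
$$[x,\Phi] = ([x,\phi_1], \ldots, [x,\phi_n]) \in e N_* .$$
If $t = (t_{jk}) \in N$, let $\Phi t$ be the row with $k$th entry $\sum_j \phi_j t_{jk}$. By Lemma \ref{coef},
\begin{equation} \label{row} [ax,\Phi] = a [x,\Phi], \qquad [x,\Phi t] = [x,\Phi] t, \qquad a \in A, \; t \in N . \end{equation}
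In particular $\{ y \in X : [y,\Phi] = 0 \}$ is a closed submodule of $X$.

The following is the crucial step. It converts an inequality between supports into an inequality between norms.

\begin{proposition} \label{dom} If $T \in \AlgLat \pi(A)$, then for every $x \in X$ and every row $\Phi$,
$$\Vert [Tx,\Phi] \Vert \leq \Vert \pi \Vert \, \Vert T \Vert \, \Vert [x,\Phi] \Vert .$$
\end{proposition}

\begin{proof} Let $K > \Vert \pi \Vert \Vert T \Vert$, and put $\omega = [x,\Phi]$ and $\rho = [Tx,\Phi]$. By Theorem \ref{comp} there is a projection $r \in N$ with
$$\rho r \precsim K \omega r, \qquad K \omega r^\perp \precsim \rho r^\perp .$$
It suffices to show that $\rho r^\perp = 0$. For then $\Vert \rho \Vert = \Vert \rho r \Vert \leq K \Vert \omega \Vert$, and we may let $K$ decrease to $\Vert \pi \Vert \Vert T \Vert$.

Suppose that $\rho r^\perp \neq 0$. Write $\omega r^\perp = m \rho r^\perp$ with $m \in N$ and $\Vert m \Vert \leq 1/K$. Choose $\epsilon > 0$ with
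$$\epsilon < \Vert \rho r^\perp \Vert, \qquad (1/K + \epsilon) \Vert \pi \Vert \Vert T \Vert < 1 .$$
Apply Theorem \ref{lus} to $\rho r^\perp$ and $m$. This gives $b \in M_n(A)$ with $\Vert b \Vert \leq 1/K + \epsilon$, and a projection $q \in N$, such that
$$b \rho r^\perp q = m \rho r^\perp q = \omega r^\perp q, \qquad \Vert \rho r^\perp q^\perp \Vert \leq \epsilon .$$
Put $t = r^\perp q$ and $a = ebe \in A$. By the choice of $\epsilon$ we have $\rho t \neq 0$. Since $\rho = e \rho$ and $\omega = e \omega$, we also have $a \rho t = \omega t$. By \eqref{row} this says that $x - aTx$ belongs to the closed submodule
$$Y = \{ y \in X : [y, \Phi t] = 0 \} .$$
The operator $S = \pi(a) T$ leaves $Y$ invariant, and $\Vert S \Vert < 1$. Therefore
$$x = \sum_{k=0}^\infty S^k (x - Sx) \in Y .$$
Hence $Tx \in Y$, that is, $\rho t = 0$. This is a contradiction.
\end{proof}

The next lemma combines von Neumann's commutation argument with standard facts about $C^*$-modules, much as in the proof of \cite[Lemma 5.5]{BN}.

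\begin{lemma} \label{mod} Let $e$ and $s$ be projections in a von Neumann algebra $N$, and let $E = e N_* s$. Suppose that $\Theta : E \to E$ is linear, and that
$$\Vert \Theta(\omega) t \Vert \leq K \Vert \omega t \Vert, \qquad \omega \in E, \; t \in N .$$
Then there is $m \in eNe$ with $\Vert m \Vert \leq K$ and $\Theta(\omega) = m \omega$ for all $\omega \in E$.
\end{lemma}

\begin{proof} Let $p \leq s$ be a projection and let $\omega \in E$. The hypothesis gives $\Theta(\omega p)(s-p) = 0$ and $\Theta(\omega(s-p)) p = 0$. Hence
$$\Theta(\omega) p = \Theta(\omega p) p = \Theta(\omega p) .$$
Now $\Vert \Theta \Vert \leq K$, and the projections in $C = sNs$ span a norm dense subspace of $C$. So $\Theta$ is a right $C$-module map. Its adjoint $\Psi$ is therefore a left $C$-module map on $E^* = sNe$.

The space $sNe$ is a left Hilbert $C^*$-module over $C$, with inner product $y w^*$. By Paschke's inequality for bounded module maps \cite[Theorem 2.8]{Pas},
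$$\Psi(y) \Psi(y)^* \leq K^2 y y^*, \qquad y \in sNe .$$
Given $y_1, \ldots, y_k \in sNe$, let $V$ and $W$ be the columns with entries $y_i$ and $\Psi(y_i)$ respectively. For any row $c$ over $C$ we have $cW = \Psi(cV)$, so that $c W W^* c^* \leq K^2 c V V^* c^*$. This implies that $W W^* \leq K^2 V V^*$ in $M_k(C)$, by \cite[Lemma IV.3.2]{Tak}. By the factorization lemma in the von Neumann algebra $M_k(N)$, there is $m \in N$ with $\Vert m \Vert \leq K$ and $W = Vm$. We may replace $m$ by $eme$.

Thus $\Psi(y_i) = y_i m$ for $i = 1, \ldots, k$. By weak* compactness of the ball of radius $K$ in $eNe$, a single $m$ serves for all $y \in sNe$. Then $\langle \Theta(\omega), y \rangle = \langle \omega, ym \rangle = \langle m \omega, y \rangle$ for all such $y$, and so $\Theta(\omega) = m\omega$.
\end{proof}

We can now solve problem (B).

\begin{theorem} \label{main} Let $\pi$ be a bounded nondegenerate representation of a $C^*$-algebra $A$ on a Banach space $X$. For $T \in B(X)$, TFAE:
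\begin{enumerate}
\item[(i)] $T \in \AlgLat \pi(A)$.
\item[(ii)] $s([Tx,\phi]) \leq s([x,\phi])$ for all $x \in X$ and $\phi \in X^*$.
\item[(iii)] There exists $m \in A^{**}$ with $\Vert m \Vert \leq \Vert \pi \Vert \Vert T \Vert$, such that $[Tx,\phi] = m [x,\phi]$ for all $x \in X$ and $\phi \in X^*$.
\item[(iv)] $T$ is the strong limit of a net $(\pi(a_\lambda))$, where $a_\lambda \in A$ and $\Vert a_\lambda \Vert \leq \Vert \pi \Vert \Vert T \Vert$.
\item[(v)] $T$ is in the strong operator closure of $\pi(A)$.
\end{enumerate}
\end{theorem}

\begin{proof} Write $K = \Vert \pi \Vert \Vert T \Vert$.

(i) $\Leftrightarrow$ (ii) \ Since $x \in \overline{Ax}$, condition (i) says that $Tx \in \overline{Ax}$ for every $x$. Now use Proposition \ref{supp}.

(i) $\Rightarrow$ (iii) \ Fix a row $\Phi = (\phi_1, \ldots, \phi_n)$, and use the notation from the start of this section. Let $E$ be the closure in $eN_*$ of $\{ [x,\Phi] : x \in X \}$. By \eqref{row} and nondegeneracy, $E$ is the closed span of $AE$. Let $F$ be the closed span of $M_n(A) E$. By Lemma \ref{dens} (2), $F = N_* s$ for a projection $s \in N$. Since $E = eE$, the space $eF$ is the closed span of $e M_n(A) e E = AE$. Thus $E = e N_* s$.

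By Proposition \ref{dom}, the formula $\Theta([x,\Phi]) = [Tx,\Phi]$ is well defined, and extends to a bounded linear map $\Theta : E \to E$. Applying the same proposition to the row $\Phi t$, and using \eqref{row} and continuity, we get
$$\Vert \Theta(\omega) t \Vert \leq K \Vert \omega t \Vert, \qquad \omega \in E, \; t \in N .$$
Lemma \ref{mod} now provides $m \in eNe = M$ with $\Vert m \Vert \leq K$ and
$$[Tx,\phi_k] = m [x,\phi_k], \qquad x \in X, \; k = 1, \ldots, n .$$
For each $\phi \in X^*$, the set of $m \in M$ with $\Vert m \Vert \leq K$ and $[Tx,\phi] = m[x,\phi]$ for all $x$ is weak* compact. We have just shown that these sets have the finite intersection property. This gives (iii).

(iii) $\Rightarrow$ (iv) \ Evaluating (iii) at $1$ gives
\begin{equation} \label{impl} \phi(Tx) = \langle [x,\phi], m \rangle, \qquad x \in X, \; \phi \in X^* . \end{equation}
By Goldstine's theorem, $m$ is a weak* limit of elements of $A$ of norm at most $K$. So $T$ is in the weak operator closure of the convex set $\{ \pi(a) : \Vert a \Vert \leq K \}$. This coincides with the strong operator closure.

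The implications (iv) $\Rightarrow$ (v) $\Rightarrow$ (i) are obvious.
\end{proof}

The closed span of all the coefficients $[x,\phi]$ is an $A$-bimodule, by Lemma \ref{coef}. So by Lemma \ref{dens} (2) it equals $M_* z$ for a central projection $z \in M$.

\begin{corollary} \label{opalg} For each $T \in \AlgLat \pi(A)$ there is a unique $m_T \in Mz$ satisfying \eqref{impl}. The map $T \mapsto m_T$ is an algebra homomorphism, and
$$\Vert \pi \Vert^{-1} \Vert T \Vert \leq \Vert m_T \Vert \leq \Vert \pi \Vert \Vert T \Vert .$$
Thus $\AlgLat \pi(A)$ is isomorphic to a closed algebra of Hilbert space operators, isometrically so if $\pi$ is contractive. If $X$ contains no isomorphic copy of $c_0$, then the range of this map is all of $Mz$.
\end{corollary}

\begin{proof} Take $m_T = mz$, with $m$ as in Theorem \ref{main} (iii). Uniqueness and linearity follow from the definition of $z$, and the lower bound follows from \eqref{impl}. Since $[STx,\phi] = m_S m_T [x,\phi]$, we have $m_{ST} = m_S m_T$.

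Suppose that $X$ contains no copy of $c_0$. Then every bounded linear map from $A$ to $X$ is weakly compact \cite{ADG}. In particular this holds for $R_x : a \mapsto ax$, so that $R_x^{**}(M) \subset X$. Given $m \in Mz$, the bounded operator $Tx = R_x^{**}(m)$ satisfies \eqref{impl}. As in the proof of (iii) $\Rightarrow$ (iv), it lies in the strong closure of $\pi(A)$. Hence $T \in \AlgLat \pi(A)$ and $m_T = m$.
\end{proof}

The following is the noncommutative form of Bade's theorem.

\begin{corollary} If $A$ is a von Neumann algebra, and $\pi$ is continuous from the weak* topology to the weak operator topology, then $\pi(A) = \AlgLat \pi(A)$.
\end{corollary}

\begin{proof} If $T \in \AlgLat \pi(A)$, take a bounded net $(a_\lambda)$ as in Theorem \ref{main} (iv). Then $T = \pi(a)$ for any weak* cluster point $a$ of this net.
\end{proof}

\begin{xrem} (1) \ Nondegeneracy is not a real restriction. If $\pi$ is any bounded representation, adjoin a new identity to $A$ and represent it by $I_X$. Theorem \ref{main} then says that $\AlgLat \pi(A)$ is the strong closure of $\pi(A) + \mathbb{C} I_X$.

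(2) \ Let $A$ act on itself by left multiplication. The strong closure of $\pi(A)$ is the left multiplier algebra of $A$, so we recover the theorem of Shul'man mentioned in the introduction. This example also shows that the range of the map in Corollary \ref{opalg} need not be selfadjoint, since a left multiplier need not be a multiplier.
\end{xrem}

\section{Irreducible representations}

We turn to problem (A). The equivalence of (i) and (iii) below is Kadison's theorem \cite{Kad} in the case of a $*$-representation.

\begin{theorem} \label{irr} Let $\pi$ be a nonzero bounded representation of a $C^*$-algebra $A$ on a Banach space $X$. TFAE:
\begin{enumerate}
\item[(i)] The only closed submodules of $X$ are $0$ and $X$.
\item[(ii)] $\pi(A)$ is strongly dense in $B(X)$.
\item[(iii)] $Ax = X$ for every nonzero $x \in X$.
\item[(iv)] There are an irreducible $*$-representation $\sigma$ of $A$ on a Hilbert space $H$, and a bounded invertible operator $S : H \to X$, with $\pi(a) = S \sigma(a) S^{-1}$ for all $a \in A$.
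\end{enumerate}
In {\rm (iv)} one may arrange that $\Vert S \Vert \Vert S^{-1} \Vert \leq \Vert \pi \Vert^2$. In particular, if $\pi$ is contractive and satisfies {\rm (i)}, then $X$ is isometric to a Hilbert space.
\end{theorem}

\begin{proof} It is clear that each of (ii), (iii) and (iv) implies (i). So assume (i). The closed span of $\pi(A)X$ is a nonzero submodule, so $\pi$ is nondegenerate. Also $\AlgLat \pi(A) = B(X)$, and so Theorem \ref{main} gives (ii).

Fix a unit vector $x \in X$. For each $y \in X$ there is an operator $T$ of rank at most one with $Tx = y$ and $\Vert T \Vert = \Vert y \Vert$. By Theorem \ref{main} (iv), $y$ lies in the closure of
$$\{ ax : a \in A, \; \Vert a \Vert \leq \Vert \pi \Vert \Vert y \Vert \} .$$
The successive approximation step in the proof of the open mapping theorem now applies. It shows that for each $\epsilon > 0$ there is $a \in A$ with $ax = y$ and $\Vert a \Vert \leq (\Vert \pi \Vert + \epsilon) \Vert y \Vert$. This proves (iii). If $L = \{ a \in A : ax = 0 \}$, we also obtain
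\begin{equation} \label{quo} \Vert \pi \Vert^{-1} \Vert a + L \Vert \leq \Vert ax \Vert \leq \Vert \pi \Vert \Vert a + L \Vert, \qquad a \in A . \end{equation}

Choose $v \in A$ with $vx = x$. Then $a - av \in L$ for all $a$, so the left ideal $L$ is modular. It is maximal by (iii). Hence $L$ is the left kernel of a pure state \cite[2.9.5]{Dix}. Let $(\sigma, H, \xi)$ be the GNS triple of this state. By Kadison's transitivity theorem, in the form with norm control \cite[Theorem II.4.18]{Tak}, the map $a + L \mapsto \sigma(a) \xi$ is an isometry of $A/L$ onto $H$. Define $S \sigma(a) \xi = ax$. This is a bijection from $H$ onto $X$ which intertwines $\sigma$ and $\pi$. By \eqref{quo}, both $S$ and $S^{-1}$ have norm at most $\Vert \pi \Vert$.
\end{proof}

Thus any bounded representation of a $C^*$-algebra, on a Banach space which is not isomorphic to a Hilbert space, has a nontrivial closed invariant subspace. We give one application to groups. Recall that the Fourier--Stieltjes algebra $B(G) = C^*(G)^*$ of a locally compact group $G$ consists of the coefficient functions of its continuous unitary representations.

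\begin{corollary} Let $U$ be a strongly continuous representation of a locally compact group $G$ on a Banach space $X$, with no nontrivial closed invariant subspace. Then $U$ is similar to a unitary representation iff all the functions $g \mapsto \phi(U_g x)$, for $x \in X$ and $\phi \in X^*$, belong to $B(G)$.
\end{corollary}

\begin{proof} Necessity is clear. Conversely, suppose that these functions lie in $B(G)$. Convergence in $B(G)$ implies uniform convergence. So by the closed graph theorem the resulting bilinear map $X \times X^* \to B(G)$ is separately continuous, and hence bounded. It follows that $U$ is uniformly bounded, and that its integrated form extends from $L^1(G)$ to a bounded nondegenerate representation $\pi$ of $C^*(G)$. The closed invariant subspaces for $\pi$ and $U$ are the same. Let $S$ and $\sigma$ be as in Theorem \ref{irr} (iv). Since $U_g \pi(f) = \pi(\delta_g * f)$ for $f \in L^1(G)$, the operator $S$ intertwines $U$ with the unitary representation associated with $\sigma$.
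\end{proof}

\section{Appendix: A related question on closed left ideals}

One might hope to weaken (i) of Theorem \ref{irr} to the requirement that any two nonzero closed submodules have nonzero intersection. For the module $A/L$, where $L$ is a proper closed left ideal, this says that $L$ is {\em meet irreducible}: it is not the intersection of two strictly larger closed left ideals. Akemann and Bice asked, in the equivalent language of hereditary subalgebras, whether every such $L$ is maximal \cite[Question 1]{AB}. This is true if $A$ is commutative. We show that it is false in general. The face $F$ in the proof is an instance of what is called a prime simplex in Choquet theory.

\begin{proposition} The CAR algebra $A$ has a proper closed left ideal which is meet irreducible but not maximal.
\end{proposition}

\begin{proof} Let $\sigma_1, \sigma_2, \ldots$ be pairwise inequivalent irreducible $*$-representations of $A$, for example those given by suitable product states. Each $\sigma_n$ is faithful, and its range contains no nonzero compact operator. By Glimm's lemma \cite[11.2.1]{Dix}, the vector states of $\sigma_n$ are weak* dense in the state space of $A$. Fix a metric for the weak* topology on the state space.

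Let $f_1$ be a vector state of $\sigma_1$. For $n \geq 2$, choose inductively a vector state $f_n$ of $\sigma_n$ within distance $1/n$ of the state
$$g_n = 2^{1-n} f_1 + \sum_{k<n} 2^{-k} f_k .$$
The $g_n$ converge in norm to $g = \sum_k 2^{-k} f_k$. Hence $f_n \to g$ weak*. Let $L_n = \{ a : f_n(a^*a) = 0 \}$, and let $L = \bigcap_n L_n$.

Consider the convex set
$$F = \Big\{ \sum_n t_n f_n : t_n \geq 0, \; \sum_n t_n = 1 \Big\} .$$
The set $\{ f_n \} \cup \{ g \}$ is weak* compact, and $g \in F$. So $F$ is the set of barycenters of probability measures on this set, and is therefore weak* compact. The commutant of $\bigoplus_n \sigma_n$ consists of the diagonal scalar operators. Hence any positive functional dominated by $\sum_n t_n f_n$ has the form $\sum_n t_n' f_n$ with $t_n' \geq 0$. Thus $F$ is a weak* closed face of the state space. By the correspondence between closed faces and closed left ideals \cite[Theorem 3.10.7]{Ped}, $F$ consists of all the states whose left kernel contains $L$. The pure states among these are just the $f_n$.

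Every closed left ideal is the intersection of the left kernels of pure states that contain it \cite[2.9.5]{Dix}. So each closed left ideal $J \supset L$ equals $\bigcap_{n \in I} L_n$ for some $I \subset \mathbb{N}$. If $I$ is infinite and $a \in J$, then $g(a^*a) = \lim_{n \in I} f_n(a^*a) = 0$. This forces $a \in L$, and so $J = L$.

Consequently, the intersection of two closed left ideals strictly containing $L$ has the form $\bigcap_{n \in I} L_n$ with $I$ finite. Pick $k \notin I$. Kadison's transitivity theorem for finitely many inequivalent representations \cite[2.8.3]{Dix} gives an element of this intersection which is not in $L_k$. So the intersection is not $L$, and $L$ is meet irreducible. Taking $I = \{1\}$ in the same argument shows that $L \subsetneq L_1 \subsetneq A$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAK} Y. A. Abramovich, E. L. Arenson, and A. K. Kitover, {\em Banach $C(K)$-modules and operators preserving disjointness}, Pitman Research Notes in Math. 277, Longman, 1992.

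\bibitem{AB} C. A. Akemann and T. Bice, {\em Hereditary $C^*$-subalgebra lattices}, Adv. Math. 285 (2015), 101--137; arXiv:1410.0093.

\bibitem{ADG} C. A. Akemann, P. G. Dodds, and J. L. B. Gamlen, {\em Weak compactness in the dual space of a $C^*$-algebra}, J. Funct. Anal. 10 (1972), 446--450.

\bibitem{Bade} W. G. Bade, {\em On Boolean algebras of projections and algebras of operators}, Trans. Amer. Math. Soc. 80 (1955), 345--360.

\bibitem{Bar} B. A. Barnes, {\em Representations of $B^*$-algebras on Banach spaces}, Pacific J. Math. 50 (1974), 7--18.

\bibitem{BN} D. P. Blecher and M. Neal, {\em Open projections in operator algebras I: Comparison theory}, Studia Math. 208 (2012), 117--150.

\bibitem{Dix} J. Dixmier, {\em $C^*$-algebras}, North-Holland, 1977.

\bibitem{Haa} U. Haagerup, {\em Solution of the similarity problem for cyclic representations of $C^*$-algebras}, Ann. of Math. 118 (1983), 215--240.

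\bibitem{HO1} D. Hadwin and M. Orhon, {\em Reflexivity and approximate reflexivity for bounded Boolean algebras of projections}, J. Funct. Anal. 87 (1989), 348--358.

\bibitem{HO2} D. Hadwin and M. Orhon, {\em A noncommutative theory of Bade functionals}, Glasgow Math. J. 33 (1991), 73--81.

\bibitem{Hiai} F. Hiai, {\em Lectures on selected topics in von Neumann algebras}, EMS Press, 2021.

\bibitem{Kad} R. V. Kadison, {\em Irreducible operator algebras}, Proc. Nat. Acad. Sci. U.S.A. 43 (1957), 273--276.

\bibitem{OAI} OpenAI, {\em Kadison's similarity theorem through uniform derivation estimates}, preprint, September 2026, github.com/openai/math.

\bibitem{ORT} E. Ortega, M. R{\o}rdam, and H. Thiel, {\em The Cuntz semigroup and comparison of open projections}, J. Funct. Anal. 260 (2011), 3474--3493.

\bibitem{Pas} W. L. Paschke, {\em Inner product modules over $B^*$-algebras}, Trans. Amer. Math. Soc. 182 (1973), 443--468.

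\bibitem{Ped} G. K. Pedersen, {\em $C^*$-algebras and their automorphism groups}, Academic Press, 1979.

\bibitem{Pis} G. Pisier, {\em Similarity problems and completely bounded maps}, 2nd ed., Lecture Notes in Math. 1618, Springer, 2001.

\bibitem{Sai} K. Sait\^o, {\em Non-commutative extension of Lusin's theorem}, T\^ohoku Math. J. 19 (1967), 332--340.

\bibitem{Shu} V. S. Shul'man, {\em Operators preserving ideals in $C^*$-algebras}, Studia Math. 109 (1994), 67--72.

\bibitem{Tak} M. Takesaki, {\em Theory of operator algebras I}, Springer, 1979.

\bibitem{Terp} M. Terp, {\em $L^p$ spaces associated with von Neumann algebras}, Notes, Copenhagen University, 1981.

\end{thebibliography}

\end{document}
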